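\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}
\usepackage[a4paper, margin=1.2in]{geometry}

\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\sym}{\operatorname{Sym}}
\newcommand{\alt}{\operatorname{Alt}}
\newcommand{\eppa}{\operatorname{eppa}}
\newcommand{\paut}[1]{\operatorname{PAut}(#1)}
\newcommand{\is}[1]{\operatorname{PSym}(#1)}
\newcommand{\Sgrp}{\mathcal{S}}
\newcommand{\RG}{\mathbb{G}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Probl}[Thm]{Problem}

\title[The EPPA numbers of almost all graphs]{Partial automorphism monoids and the EPPA numbers of almost all graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

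\begin{document}

\begin{abstract}
An EPPA-witness for a finite graph is a graph which contains it as an induced subgraph, and whose automorphisms extend all of its partial automorphisms.
We prove that, for almost all graphs on $n$ vertices, the smallest witness has $2^{\Theta(n)}$ vertices; the best lower bound known before was $n^{2-o(1)}$.
The proof compares the inverse monoid of partial automorphisms with the inverse monoids induced by the quotients of a witness, using their elements of rank $2$ and their maximal subgroups.
We also find the exact order of the smallest witness for all large connected triangle-free graphs of bounded degree, and in particular for all long cycles.
\end{abstract}

\maketitle

\section{Introduction}

A finite graph may have no symmetry of its own and still be a part of a highly symmetric one.
Almost all graphs have a trivial automorphism group \cite{ER}, but every graph has many \emph{partial automorphisms}, that is, isomorphisms between its induced subgraphs.
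Hrushovski \cite{Hru} proved that all of these can be made global at the same time: every finite graph $\Gamma$ is an induced subgraph of a finite graph $\Delta$ such that each partial automorphism of $\Gamma$ extends to an automorphism of $\Delta$.
This fact, known as the \emph{extension property for partial automorphisms} (EPPA), is a key step in the proof of the small index property of the countable random graph \cite{HHLS}.
Such a graph $\Delta$ is called an \emph{EPPA-witness} for $\Gamma$, and the least order of a witness is the \emph{EPPA number} $\eppa(\Gamma)$.

The question of how large a witness has to be goes back to Hrushovski's paper, and it has been answered quite accurately for the worst graphs.
Improving a bound of Herwig and Lascar \cite{HL}, Evans, Hubi\v{c}ka, Kone\v{c}n\'y and Ne\v{s}et\v{r}il \cite{EHKN} showed that every graph of order $n$ has a witness of order $n2^{n-1}$.
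In the other direction, Hrushovski found graphs which need about $2^{n/2}$ vertices, and Bradley-Williams, Cameron, Hubi\v{c}ka and Kone\v{c}n\'y \cite{BCHK} found graphs which need at least a constant times $2^n/\sqrt n$.

These examples, however, say little about graphs in general.
Both lower bounds are obtained by permuting an independent set of linear size, while the independent sets and cliques of a typical graph have at most about $2\log_2 n$ vertices.
For the random graph $\RG(n,1/2)$, the same argument gives only $n^{2-o(1)}$ \cite[Theorem 1.4]{BCHK}, and the authors of \cite{BCHK} pose the problem of improving this estimate.
To our knowledge, it has remained open even whether almost all graphs have a witness of polynomial order.

In this paper, we show that the EPPA number of almost every graph is exponential.
Our approach rests on an idea of Jajcay, Jajcayov\'a, Szak\'acs and Szendrei \cite{JJSS}.
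They regard the partial automorphisms of $\Gamma$ as an inverse monoid $\paut\Gamma$, and show that this monoid is governed by its elements of rank $2$, which fall into two $\mathcal D$-classes, the edges and the non-edges, and which determine $\Gamma$ up to complementation.
We apply this idea to the inverse monoids which \emph{contain} $\paut\Gamma$.
Every quotient of a witness by a system of blocks induces such a monoid.
Either the monoid still determines $\Gamma$, or the two $\mathcal D$-classes have merged in it.
We prove that a monoid which contains $\paut\Gamma$ for very many graphs $\Gamma$ must contain a large symmetric group.
In this way, a large symmetric group reappears in a quotient of the witness, although it is absent from the graph.

The notions we need from graph theory are collected in Section \ref{sec:graph}, and those from semigroup and group theory in Section \ref{sec:sem}.
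Section \ref{sec:struc} deals with the inverse monoids containing $\paut\Gamma$.
In Section \ref{sec:small}, we prove a structure theorem, Theorem \ref{thm:structure}, which attaches to a smallest witness either a primitive group or a system of small sets.

In Theorem \ref{thm:count}, we deduce that at most $(Kn/\ell)^{10\ell n}$ graphs on $n$ labeled vertices have a witness of order at most $2^\ell$, where $K$ is an absolute constant.
This leads to our main result, Theorem \ref{thm:random}: there is a constant $c>0$ such that, for all $p\le 1/2$, asymptotically almost surely
\[
\eppa(\RG(n,p))>2^{cnp}.
\]
We also show that the average EPPA number of a graph of order $n$ is less than $3\cdot 2^n$.
Thus $\eppa(\Gamma)=2^{\Theta(n)}$ for almost all graphs $\Gamma$.
We do not determine the base of the exponential, and the proof depends on the classification of finite simple groups through the results quoted in Section \ref{sec:sem}.

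In Section \ref{sec:exact}, we apply the structure theorem to individual graphs.
Theorem \ref{thm:exact} states that a witness constructed by Herwig and Lascar is a smallest one for every large connected triangle-free graph of bounded degree.
Hence $\eppa(C_n)=\binom n2$ for all long cycles $C_n$, which solves a second problem from \cite{BCHK}.

Let us indicate how our arguments are related to earlier ones.
Comparing the number of graphs with the number of possible symmetric supergraphs is an old method.
Babai and S\'os \cite{BS} used counting to show that most graphs of order $n$ are not induced subgraphs of any vertex-transitive graph of order less than a constant times $n^2/\log^2n$.
The method cannot be applied to witnesses directly, because there are far too many transitive groups, and so we count only primitive groups, by a theorem of Pyber and Shalev \cite{PS}.
To get back from a primitive quotient to the witness, we use the supports and the Unaffected Stabilizer Theorem from Babai's work on graph isomorphism \cite{Bab}.
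Our starting point, that a smallest witness is vertex-transitive, is observed in \cite{BCHK}.

Finally, we mention two recent papers on neighboring questions.
Brenner, Hubi\v{c}ka and Kone\v{c}n\'y \cite{BHK} study EPPA for the reducts of the countable random graph, whereas our random graphs are finite and the issue is the order of a witness.
Jajcayov\'a and Pastorek \cite{JP} also use $\paut\Gamma$ to measure asymmetry, but they do so by the largest rank of a nontrivial partial automorphism, without passing to a supergraph.

\section{Preliminaries from Graph Theory}\label{sec:graph}

All graphs $\Gamma=(X,E)$ are finite and simple, and all logarithms are to the base $2$.
A \emph{non-edge} is a pair of distinct non-adjacent vertices, and $\alpha(\Gamma)$ is the largest size of an independent set.
We call $\Gamma$ \emph{degenerate} if $\Gamma$ or its complement is a disjoint union of complete graphs.
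There are at most $2n^n$ degenerate graphs on a given set of $n$ vertices, and a non-degenerate graph has both an edge and a non-edge.

In the random graph $\RG(n,p)$, each pair of the $n$ vertices is an edge with probability $p$, independently of the other pairs.
An event holds \emph{asymptotically almost surely} if its probability tends to $1$ as $n\to\infty$.

We write \emph{witness} for EPPA-witness.
Clearly, $\eppa(\Gamma)$ is at least the order of $\Gamma$, and it does not change when $\Gamma$ is replaced by its complement.
If $\Gamma$ has $n$ vertices, $q$ edges and maximum degree $d\ge2$, then
\begin{equation}\label{eq:HL}
\eppa(\Gamma)\le\binom{dn-q}{d}.
\end{equation}
This is the bound of Herwig and Lascar \cite[Section 4.1]{HL}, in the form given in \cite[Section 2]{BCHK}.
The vertices of their witness are the $d$-element subsets of a set of size $dn-q$, and two of them are adjacent if they intersect.

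We need two notions concerning set systems.
An indexed family of sets $(T_x)_{x\in X}$ is a \emph{sunflower} with \emph{kernel} $Q$ if $T_x\cap T_y=Q$ for all distinct $x,y\in X$; the sets $T_x\setminus Q$ are its \emph{petals}.
A family $\mathcal F$ of sets \emph{shatters} a set $Y$ if every subset of $Y$ is of the form $F\cap Y$ with $F\in\mathcal F$.

\begin{Lem}[Sauer \cite{Sau}, Shelah \cite{She}]\label{lem:sauer}
Let $1\le k\le n$. If a family of subsets of an $n$-element set shatters no $k$-element set, then it has at most $\sum_{j<k}\binom nj\le(en/k)^k$ members.
\end{Lem}

The two problems from \cite{BCHK} which we address can now be stated as follows.

\begin{Probl}\label{probl:random}
Improve the bounds $n^{2-o(1)}\le\eppa(\RG(n,1/2))\le n2^{n-1}$, which hold asymptotically almost surely.
\end{Probl}

\begin{Probl}\label{probl:cycles}
It is known that $(\frac18+o(1))n^2\le\eppa(C_n)\le(\frac12+o(1))n^2$. Determine the coefficient of $n^2$.
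\end{Probl}

\section{Preliminaries from semigroup and group theory}\label{sec:sem}

Here we fix our notation for inverse monoids, which follows \cite{JJSS}, and state the results on permutation groups that the proofs rely on.
All groups are finite and act on the left.

\subsection{Partial permutations}

A \emph{partial permutation} of a set $X$ is a bijection between two subsets of $X$, and its \emph{rank} is the size of its domain.
These maps form the inverse monoid $\is X$ under composition.
An \emph{inverse submonoid} of $\is X$ is a submonoid closed under taking inverses.
If it contains the identity map $\id_Y$ of every subset $Y\subseteq X$, then it is called \emph{full}, and it is closed under taking restrictions.
The partial automorphisms of a graph $\Gamma=(X,E)$ form a full inverse submonoid $\paut\Gamma$, which contains all partial permutations of rank at most $1$.

We use two facts from \cite{JJSS}.
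A partial permutation of rank at least $2$ lies in $\paut\Gamma$ if and only if all of its rank $2$ restrictions do \cite[Lemma 4.1]{JJSS}.
Two graphs on $X$ with the same partial automorphism monoid are equal or complementary \cite[Corollary 5.2]{JJSS}.

Let $\Sgrp$ be a full inverse submonoid of $\is X$.
We call $Y\subseteq X$ \emph{symmetric} for $\Sgrp$ if $\Sgrp$ contains every permutation of $Y$, regarded as a partial permutation of $X$ with domain $Y$.
In other words, the maximal subgroup of $\Sgrp$ at $\id_Y$ is the whole symmetric group $\sym(Y)$.
The largest size of a symmetric set is denoted by $\sigma(\Sgrp)$.
For example, the symmetric sets for $\paut\Gamma$ are the cliques and the independent sets of $\Gamma$.

\subsection{Hosts}

Let a group $G$ act on a finite set $\Omega$, and let $\iota\colon X\to\Omega$ be any map.
We say that $g\in G$ \emph{induces} $\varphi\in\is X$ if
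\[
g\,\iota(x)=\iota(\varphi(x))\quad\text{for every }x\in\dom\varphi .
\]
The partial permutations induced by the elements of $G$ form a full inverse submonoid of $\is X$, which we denote by $\Sgrp(G,\iota)$.

The triple $(G,\Omega,\iota)$ is a \emph{host} of the graph $\Gamma=(X,E)$ if $\paut\Gamma\subseteq\Sgrp(G,\iota)$, and it is an \emph{exact} host if equality holds.
If $\Delta$ is a witness for $\Gamma$, then $\aut(\Delta)$, the vertex set of $\Delta$ and the inclusion map form an exact host.
The advantage of hosts over witnesses is that they pass to quotients: if $\pi\colon\Omega\to\Omega'$ commutes with the actions of $G$, then $\Sgrp(G,\iota)\subseteq\Sgrp(G,\pi\iota)$.
Thus $(G,\Omega',\pi\iota)$ is a host whenever $(G,\Omega,\iota)$ is.

\subsection{Permutation groups}\label{ssec:groups}

The stabilizer of a point $\omega$ in $G$ is denoted by $G_\omega$.
A \emph{section} of $G$ is a quotient of a subgroup of $G$.
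A sequence of points is an \emph{irredundant base} if the pointwise stabilizers of its initial segments decrease strictly from $G$ to the trivial group.

Given positive integers $m$ and $r$, we put $D_i=\{i\}\times\{1,\dots,m\}$ and $D=D_1\cup\dots\cup D_r$.
Let $W(m,r)\cong\sym(m)\wr\sym(r)$ be the group of all permutations of $D$ which permute the parts $D_i$.
For $Y\subseteq D$, we regard $\alt(Y)$ as a subgroup of $\sym(D)$ fixing the points outside $Y$.
A primitive group $G\le\sym(\Omega)$ is \emph{large base} if there are $m$, $r$ and $1\le t\le m/2$ such that $\Omega$ can be identified with the set of all subsets of $D$ meeting each $D_i$ in $t$ points, and
\[
\alt(D_1)\times\dots\times\alt(D_r)\le G\le W(m,r).
\]

\begin{Thm}[Pyber and Shalev \cite{PS}]\label{thm:PS}
There is an absolute constant $c_0>0$ such that, for every $N\ge2$, the primitive subgroups of $\sym(N)$ form at most $N^{c_0\log N}$ conjugacy classes.
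\end{Thm}

\begin{Thm}[Kelsey and Roney-Dougal {\cite[Theorem 1.1]{KRD}}]\label{thm:KRD}
If a primitive group of degree $N\ge2$ is not large base, then each of its irredundant bases has fewer than $5\log N$ points.
\end{Thm}

\begin{Thm}[Jordan, Liebeck; see {\cite[Theorem 5.2A]{DM}}]\label{thm:JL}
Let $|Y|=m\ge10$ and $1\le t\le m/2$. If the index of a subgroup $H$ in $\alt(Y)$ is smaller than both $\binom mt$ and $\frac12\binom m{\lfloor m/2\rfloor}$, then there is an $H$-invariant set $T\subseteq Y$ such that $|T|<t$ and $\alt(Y\setminus T)\le H$.
\end{Thm}

The last result is the Unaffected Stabilizer Theorem; see also the exposition in \cite{Hel}.

\begin{Thm}[Babai {\cite[Section 1.3]{Bab}}]\label{thm:Babai}
Let $P\le\sym(\Omega)$, and let $\theta\colon P\to\alt(Y)$ be a surjective homomorphism, where $|Y|>\max\{8,\,2+\log|\Omega|\}$.
Then $\theta$ maps the pointwise stabilizer in $P$ of the set $\{\omega\in\Omega:\theta(P_\omega)=\alt(Y)\}$ onto $\alt(Y)$.
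\end{Thm}

\section{The structure of inverse monoids containing a partial automorphism monoid}\label{sec:struc}

Our first two lemmas concern the elements of rank $2$.
Note that any bijection between two edges, or between two non-edges, is a partial automorphism.

\begin{Lem}\label{lem:rank2}
Let $\Gamma=(X,E)$ be a graph, and let $\Sgrp$ be an inverse submonoid of $\is X$ which properly contains $\paut\Gamma$.
Then $\Sgrp$ contains every partial permutation of rank $2$.
\end{Lem}

\begin{proof}
An element of $\Sgrp\setminus\paut\Gamma$ has a rank $2$ restriction $\psi$ which is not a partial automorphism, and $\psi\in\Sgrp$ because $\Sgrp$ is full.
One of $\psi$ and $\psi^{-1}$ maps an edge onto a non-edge, and the other maps a non-edge onto an edge.
Composing them on both sides with partial automorphisms of rank $2$, we obtain all partial permutations of rank $2$ outside $\paut\Gamma$.
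\end{proof}

\begin{Lem}\label{lem:kernel}
If $(G,\Omega,\iota)$ is a host of a non-degenerate graph $\Gamma$, then $\iota$ is constant or injective.
If the host is exact, then $\iota$ is injective.
\end{Lem}

\begin{proof}
If $\iota$ identifies the ends of one edge, then it identifies the ends of every edge, and the same is true of non-edges.
Hence, if $\iota$ is neither constant nor injective, the pairs it identifies are exactly the edges or exactly the non-edges.
Then $\Gamma$ or its complement is the disjoint union of the complete graphs on the fibers of $\iota$, a contradiction.
Finally, a constant map $\iota$ gives $\Sgrp(G,\iota)=\is X\ne\paut\Gamma$.
\end{proof}

At most two graphs satisfy $\paut\Gamma=\Sgrp$.
The next proposition is a counterpart of this fact for the inclusion $\paut\Gamma\subseteq\Sgrp$.

\begin{Prop}\label{prop:shatter}
Let $|X|=n$ and $1\le k\le n$, and let $\Sgrp$ be a full inverse submonoid of $\is X$ with $\sigma(\Sgrp)\le k$.
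Then there are at most $(en/k)^{kn}$ graphs $\Gamma$ on $X$ such that $\paut\Gamma\subseteq\Sgrp$.
\end{Prop}

\begin{proof}
Let $\mathcal C$ be the set of these graphs, and let $X=\{x_1,\dots,x_n\}$.
Fix $i$ and a graph $\Gamma_0$ on $X_0=\{x_1,\dots,x_{i-1}\}$.
Let $\mathcal C_0$ consist of the members of $\mathcal C$ which induce $\Gamma_0$ on $X_0$.
For each member of $\mathcal C_0$, take the set of neighbors of $x_i$ in $X_0$, and let $\mathcal F$ be the family of the sets so obtained.
It suffices to show that $|\mathcal F|\le(en/k)^k$, since the members of $\mathcal C$ can then be counted by adding one vertex at a time.

Suppose that $\mathcal F$ shatters a $k$-element set $Y\subseteq X_0$.
For every $y\in Y$, there is then a graph $\Gamma\in\mathcal C_0$ in which $x_i$ has the same neighbors in $Y$ as $y$ has in $\Gamma_0$.
In particular, $x_i$ and $y$ have the same neighbors in $Y\setminus\{y\}$.
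Therefore the permutation of $Y\cup\{x_i\}$ which transposes $x_i$ and $y$ and fixes the other points is a partial automorphism of $\Gamma$, and so it lies in $\Sgrp$.
The graph $\Gamma$ depends on $y$, but $\Sgrp$ does not.
These $k$ transpositions generate $\sym(Y\cup\{x_i\})$, so $\sigma(\Sgrp)\ge k+1$, a contradiction.
The bound on $|\mathcal F|$ now follows from Lemma \ref{lem:sauer}.
\end{proof}

We close the section by describing the symmetric sets of a monoid induced by an action on subsets.

\begin{Lem}\label{lem:sunflower}
Let a group $G$ act on a finite set $D$, and hence on its subsets.
Let $T\colon x\mapsto T_x$ assign an $s$-element subset of $D$ to each $x\in X$, and let $Y$ be a symmetric set for $\Sgrp(G,T)$ with $|Y|\ge s+2$.
Then the following hold:
\begin{enumerate}
\item\label{sun:i} $(T_y)_{y\in Y}$ is a sunflower, with kernel $Q$, say;
\item\label{sun:ii} if $x\in X$ and $|T_x\cap T_y|=|Q|$ for more than $s$ elements $y\in Y$, then $Q\subseteq T_x$;
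\item\label{sun:iii} if $|T_x\cap T_y|$ is the same for all distinct $x,y\in X$, then $(T_x)_{x\in X}$ is a sunflower.
\end{enumerate}
\end{Lem}

\begin{proof}
For $a\in D$, put $Y_a=\{y\in Y:a\in T_y\}$.
If $g\in G$ induces $\varphi\in\sym(Y)$, then $Y_{ga}=\varphi(Y_a)$.
Suppose that some $Y_a$ has size $j$ with $2\le j\le|Y|-1$.
Then every $j$-element subset of $Y$ is of the form $Y_b$ with $b\in D$.
A given $y\in Y$ lies in $\binom{|Y|-1}{j-1}\ge|Y|-1>s$ of these subsets, and the corresponding points $b$ are distinct elements of $T_y$.
This is impossible.
Thus each point of $D$ lies in at most one or in all of the sets $T_y$, which proves (\ref{sun:i}).

The petals are pairwise disjoint, so $T_x$ meets at most $s$ of them.
Under the assumption of (\ref{sun:ii}), there is therefore some $y\in Y$ with $T_x\cap T_y\subseteq Q$ and $|T_x\cap T_y|=|Q|$, whence $Q\subseteq T_x$.
In (\ref{sun:iii}), the common size is $|Q|$.
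By (\ref{sun:ii}), every $T_x$ contains $Q$, and so any two of the sets meet exactly in $Q$.
\end{proof}

\section{What does a small witness look like?}\label{sec:small}

The theorem of this section extracts from a smallest witness one of two objects, both of which have short descriptions.
We prepare for it by studying permutation groups which map onto large alternating groups.

In the next two statements, $\ell$ is a positive integer, $G\le\sym(\Omega)$ with $|\Omega|\le2^\ell$, and $\theta\colon G\to W(m,r)$ is a homomorphism such that
\begin{equation}\label{eq:giant}
m>10\ell\quad\text{and}\quad\alt(D_1)\times\dots\times\alt(D_r)\le\theta(G).
\end{equation}
We let $G$ act on $D$ through $\theta$.

For $\omega\in\Omega$, the group $H_i(\omega)=\theta(G_\omega)\cap\alt(D_i)$ has index at most $2^\ell$ in $\alt(D_i)$.
Since $\binom m{\lfloor m/2\rfloor}\ge\binom m\ell>10^\ell$, Theorem \ref{thm:JL} applies with $t=\ell$.
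It gives an $H_i(\omega)$-invariant set $T_i(\omega)\subseteq D_i$ such that $|T_i(\omega)|<\ell$ and $\alt(D_i\setminus T_i(\omega))\le H_i(\omega)$.
This set is unique, because its complement in $D_i$ is the only orbit of $H_i(\omega)$ of length greater than $m/2$.
We call
\[
T(\omega)=T_1(\omega)\cup\dots\cup T_r(\omega)
\]
the \emph{support} of $\omega$.
For $Z\subseteq D$, let $F(Z)$ be the pointwise stabilizer in $G$ of the set $\{\omega\in\Omega:T(\omega)\subseteq Z\}$.

\begin{Lem}\label{lem:support}
The following hold for all $\omega\in\Omega$, $g\in G$ and $Z\subseteq D$:
\begin{enumerate}
\item\label{supp:i} $T(g\omega)=gT(\omega)$ and $gF(Z)g^{-1}=F(gZ)$;
\item\label{supp:ii} $\prod_{i=1}^r\binom m{|T_i(\omega)|}\le|\Omega|$ and $|T(\omega)|\le\ell$;
\item\label{supp:iii} if $|Z\cap D_i|\le2\ell$ for every $i$, then $\theta(F(Z))$ contains $\prod_{i=1}^r\alt(D_i\setminus Z)$.
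\end{enumerate}
\end{Lem}

\begin{proof}
If $gD_i=D_j$, then conjugation by $\theta(g)$ takes $H_i(\omega)$ to $H_j(g\omega)$.
So (\ref{supp:i}) follows from the uniqueness of supports.
Consequently, the $G$-orbit of the set $T(\omega)$ has at most $|\Omega|$ members.
By (\ref{eq:giant}), this orbit contains every subset of $D$ which meets each $D_i$ in $|T_i(\omega)|$ points.
This gives the first inequality in (\ref{supp:ii}), and the second follows because $\binom mt\ge2^t$ for $t\le m/2$.

For (\ref{supp:iii}), fix $i$, and put $Y=D_i\setminus Z$ and $P=\theta^{-1}(\alt(Y))$.
Then $\theta(P)=\alt(Y)$ and $|Y|>8\ell\ge\max\{8,2+\log|\Omega|\}$.
If $T(\omega)\subseteq Z$, then $\alt(Y)\le\theta(G_\omega)$, and hence $\theta(P_\omega)=\alt(Y)$.
By Theorem \ref{thm:Babai}, we have $\theta(P\cap F(Z))=\alt(Y)$.
\end{proof}

We now construct a quotient of $\Omega$ which loses no information about pairs of points with disjoint supports.

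\begin{Prop}\label{prop:quotient}
There is a $G$-invariant equivalence relation $\approx$ on $\Omega$ with the following properties:
\begin{enumerate}
\item\label{quo:i} for every $\omega\in\Omega$ and every $B\subseteq D$ with $|B|\le2\ell$, there is a point $\tau\approx\omega$ such that $T(\tau)\cap B=\emptyset$;
\item\label{quo:ii} if $\omega\approx\tau$, $\omega'\approx\tau'$ and $T(\omega)\cap T(\omega')=T(\tau)\cap T(\tau')=\emptyset$, then $(\omega,\omega')$ and $(\tau,\tau')$ lie in the same orbit of $G$ on ordered pairs.
\end{enumerate}
\end{Prop}

\begin{proof}
Call a set $Z\subseteq D$ \emph{balanced} if $|Z\cap D_i|=\ell$ for every $i$.
We put $\omega\approx\tau$ if there is a balanced set $Z$, disjoint from $T(\omega)\cup T(\tau)$, such that $\tau\in F(Z)\omega$.

We first show that the choice of $Z$ is immaterial.
Let $Z'$ be another balanced set disjoint from $U=T(\omega)\cup T(\tau)$.
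Since $|U|\le2\ell$, Lemma \ref{lem:support}(\ref{supp:iii}) provides an element $h\in F(U)$ with $hZ=Z'$.
This element fixes both $\omega$ and $\tau$.
Hence, if $\tau=f\omega$ with $f\in F(Z)$, then $\tau=hfh^{-1}\omega$, and $hfh^{-1}\in F(Z')$.

As $m>10\ell$, the supports of any three points are avoided by a common balanced set.
By the previous paragraph, $\approx$ is therefore transitive.
It is clearly reflexive and symmetric, and it is $G$-invariant by Lemma \ref{lem:support}(\ref{supp:i}).

To prove (\ref{quo:i}), choose a balanced set $Z$ disjoint from $T(\omega)$.
Each set $D_i\setminus(Z\cup B)$ has more than $\ell$ points.
By Lemma \ref{lem:support}(\ref{supp:iii}), some $g\in F(Z)$ maps $T(\omega)$ into $D\setminus(Z\cup B)$, and we can take $\tau=g\omega$.

For (\ref{quo:ii}), we start with a special case.
Suppose that $\xi\approx\eta$ and that $T(\zeta)$ is disjoint from $T(\xi)\cup T(\eta)$.
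Extend $T(\zeta)$ to a balanced set $Z$ disjoint from $T(\xi)\cup T(\eta)$.
Some element of $F(Z)$ maps $\xi$ to $\eta$, and it fixes $\zeta$.
Thus $(\xi,\zeta)$ and $(\eta,\zeta)$ lie in the same orbit, and so do $(\zeta,\xi)$ and $(\zeta,\eta)$.

In the general case, use (\ref{quo:i}) to choose $\rho\approx\omega$ with $T(\rho)$ disjoint from $T(\omega')\cup T(\tau')$.
The special case applies to any two consecutive pairs in the sequence
\[
(\omega,\omega'),\quad(\rho,\omega'),\quad(\rho,\tau'),\quad(\tau,\tau'),
\]
and so all four lie in the same orbit.
\end{proof}

We can now answer the question in the title of the section.

\begin{Thm}[Structure of smallest witnesses]\label{thm:structure}
Let $\Gamma=(X,E)$ be a non-degenerate graph, let $N=\eppa(\Gamma)$, and let $\ell$ be an integer with $N\le2^\ell$.
Then at least one of the following holds.
\begin{enumerate}
\item\label{str:i} The graph $\Gamma$ has a host $(G,\Omega,\iota)$ such that $G$ is a primitive subgroup of $\sym(\Omega)$, $2\le|\Omega|\le N$ and $\sigma(\Sgrp(G,\iota))\le10\ell$.
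\item\label{str:ii} There are positive integers $m$, $r$ and $s$, with $m>10\ell$, $m\ge\alpha(\Gamma)$ and $s\le\ell$, and there is a map $T\colon x\mapsto T_x$ from $X$ to the $s$-element subsets of $D=D_1\cup\dots\cup D_r$, such that
\begin{enumerate}
\item[(a)] every $T_x$ meets every $D_i$, and $\prod_{i=1}^r\binom m{|T_x\cap D_i|}\le N$,
\item[(b)] $\paut\Gamma\subseteq\Sgrp(W(m,r),T)$,
\item[(c)] $(T_x)_{x\in X}$ is not a sunflower.
\end{enumerate}
\end{enumerate}
\end{Thm}

\begin{proof}
Choose an exact host $(G,\Omega,\iota)$ of $\Gamma$ with $|\Omega|$ as small as possible.
Then $|\Omega|\le N$, and we may assume that $G\le\sym(\Omega)$.
By Lemma \ref{lem:kernel}, $\iota$ is injective, so we regard $X$ as a subset of $\Omega$.
The minimality of $\Omega$ has the following consequence.
\begin{enumerate}
\item[(M)] If $H\le G$ and every partial automorphism of rank at least $2$ is induced by an element of $H$, then $H$ is transitive on $\Omega$.
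\end{enumerate}
Indeed, every partial permutation of rank at most $1$ is a restriction of a partial automorphism of rank $2$, and so it is also induced by an element of $H$.
Hence $X$ lies in a single $H$-orbit.
This orbit yields an exact host, and must therefore be $\Omega$.
In particular, $G$ is transitive.

Let $\overline\Omega$ be a coarsest $G$-invariant partition of $\Omega$ with at least two blocks; the blocks may be singletons.
The group $\overline G$ induced by $G$ on $\overline\Omega$ is primitive.
If $\overline\iota(x)$ denotes the block containing $x$, then $(\overline G,\overline\Omega,\overline\iota)$ is a host of $\Gamma$.
The map $\overline\iota$ is not constant, since otherwise (M) would imply that the stabilizer of the block containing $X$ is transitive on $\Omega$.
By Lemma \ref{lem:kernel}, $\overline\iota$ is injective.

Put $k=\sigma(\Sgrp(\overline G,\overline\iota))$, and note that $k\ge\alpha(\Gamma)$.
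If $k\le10\ell$, then (\ref{str:i}) holds, so we assume that $k>10\ell$.
There are distinct points $y_1,\dots,y_k\in\overline\Omega$ such that the setwise stabilizer of $\{y_1,\dots,y_k\}$ in $\overline G$ induces the full symmetric group on this set.
For $j<k$, an element inducing the transposition of $y_j$ and $y_k$ fixes $y_1,\dots,y_{j-1}$ and moves $y_j$.
Thus $y_1,\dots,y_{k-1}$ extends to an irredundant base.
As $k-1\ge10\ell>5\log|\overline\Omega|$, Theorem \ref{thm:KRD} shows that $\overline G$ is large base, with parameters $m$, $r$ and $t$, say.

The simple group $\alt(k)$ is a section of $\overline G\le W(m,r)$, and hence it is a section of $\sym(m)$ or of $\sym(r)$.
Comparing orders, we get $m\ge k$ or $r\ge k$.
Since $2^r\le\binom mt^r=|\overline\Omega|\le2^\ell$, the second alternative is impossible.
Therefore $m\ge k$, and the natural homomorphism $\theta\colon G\to\overline G\le W(m,r)$ satisfies (\ref{eq:giant}).

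For $x\in X$, let $T_x=T(x)$ be the support of $x$.
By Lemma \ref{lem:support} and the transitivity of $G$, these sets have a common size $s\le\ell$, and they satisfy (b) and the inequality in (a).
Moreover, every support meets every $D_i$.
For if $T(\omega)\cap D_i=\emptyset$, then $\alt(D_i)\le\theta(G_\omega)$ fixes the block containing $\omega$; but this block is identified with a subset of $D$ meeting $D_i$ in $t$ points, where $0<t<m$.

It remains to verify (c).
Suppose that $(T_x)_{x\in X}$ is a sunflower with kernel $Q$, and let $\approx$ be the relation from Proposition \ref{prop:quotient}.

First let $Q\ne\emptyset$.
If $g\in G$ induces a partial automorphism $\varphi$ whose domain contains two distinct vertices $x$ and $y$, then
\[
gQ=g(T_x\cap T_y)=T_{\varphi(x)}\cap T_{\varphi(y)}=Q.
\]
By (M), the setwise stabilizer of $Q$ in $G$ is transitive on $\Omega$.
Hence every support contains $Q$, which contradicts Proposition \ref{prop:quotient}(\ref{quo:i}) with $B=Q$.

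Now let $Q=\emptyset$.
Supports are non-empty, so Proposition \ref{prop:quotient}(\ref{quo:i}) with $B=T(\omega)$ shows that $\approx$ is not the equality relation.
The quotient $\Omega/{\approx}$ thus yields a host with fewer than $|\Omega|$ points, and this host cannot be exact.
Choose an edge $\{x,y\}$ and a non-edge $\{x',y'\}$ of $\Gamma$.
By Lemma \ref{lem:rank2}, there is an element $g\in G$ such that $gx\approx x'$ and $gy\approx y'$.
The supports of $gx$ and $gy$ are disjoint, and so are those of $x'$ and $y'$.
By Proposition \ref{prop:quotient}(\ref{quo:ii}), some element of $G$ maps $(x,y)$ to $(x',y')$.
This contradicts the exactness of $(G,\Omega,\iota)$, and completes the proof.
\end{proof}

\section{How many graphs have a small witness?}\label{sec:count}

In this section, we count the graphs covered by each case of Theorem \ref{thm:structure}, and apply the result to Problem \ref{probl:random}.

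\begin{Thm}[The number of graphs with a small witness]\label{thm:count}
There is an absolute constant $K\ge3$ such that, for all integers $1\le\ell\le n$, at most
\[
(Kn/\ell)^{10\ell n}
\]
graphs $\Gamma$ on a given set $X$ of $n$ vertices satisfy $\eppa(\Gamma)\le2^\ell$.
\end{Thm}

\begin{proof}
If $2^\ell<n$, then there is no such graph, and if $10\ell>n$, then the bound exceeds the number of all graphs on $X$.
So we may assume that $n\le2^\ell$ and that $k=10\ell\le n$.
Put $L=(en/k)^{kn}$, and note that $L\ge2$.
There are at most $2n^n\le2^{2\ell n}$ degenerate graphs, and Theorem \ref{thm:structure} applies to all the others.

In case (\ref{str:i}) of that theorem, there are at most $2^\ell$ choices for $|\Omega|$.
By Theorem \ref{thm:PS}, there are then at most $2^{c_0\ell^2}$ choices for $G$ up to relabeling the points, and there are at most $2^{\ell n}$ choices for $\iota$.
So at most $2^{(c_0+2)\ell n}$ monoids $\Sgrp(G,\iota)$ occur.
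By Proposition \ref{prop:shatter}, each of them accounts for at most $L$ graphs.

In case (\ref{str:ii}), condition (a) implies that $m\le2^\ell$ and $r\le\ell$.
Fix $m$ and $r$.
For each $x$, the numbers $|T_x\cap D_i|$ are positive and their sum is at most $\ell$, so they can be chosen in at most $\binom\ell r\le2^\ell$ ways.
Once they are chosen, (a) leaves at most $2^\ell$ possibilities for $T_x$.
Altogether, there are at most $2^{2\ell+2\ell n}\le2^{4\ell n}$ triples $(m,r,T)$.

Fix one such triple, and put $\Sgrp=\Sgrp(W(m,r),T)$.
If the numbers $|T_x\cap T_y|$ with $x\ne y$ are not all equal, then $\Sgrp$ does not contain every partial permutation of rank $2$.
In this case, Lemma \ref{lem:rank2} and (b) give $\paut\Gamma=\Sgrp$, which holds for at most two graphs.
If the numbers are all equal, then Lemma \ref{lem:sunflower}(\ref{sun:iii}) and (c) give $\sigma(\Sgrp)\le s+1\le k$, and Proposition \ref{prop:shatter} applies.
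In both cases, the triple accounts for at most $L$ graphs.

The total number of graphs is therefore at most
\[
\bigl(2^{2\ell n}+2^{(c_0+2)\ell n}+2^{4\ell n}\bigr)L\le2^{(c_0+6)\ell n}(n/\ell)^{10\ell n},
\]
and we can take $K=\max\{3,2^{(c_0+6)/10}\}$.
\end{proof}

Since $K>e$, the function $x\mapsto(Kn/x)^x$ is increasing for $0<x\le n$.
Let $0<\delta\le1/2$ and $\delta n\ge1$.
Applying the theorem with $\ell=\lceil\delta n\rceil\le2\delta n$, we see that the number of graphs on $X$ with $\eppa(\Gamma)\le2^{\delta n}$ is at most
\begin{equation}\label{eq:delta}
\left(\frac K{2\delta}\right)^{20\delta n^2}.
\end{equation}
The same bound holds trivially if $\delta n<1$ and $n\ge2$, because then $2^{\delta n}<n$.
As $\delta\log(K/2\delta)$ tends to $0$ with $\delta$, we obtain the following.

\begin{Cor}\label{cor:classes}
For every $\varepsilon>0$, there is a $\delta>0$ such that at most $2^{\varepsilon n^2}$ graphs on $n\ge2$ labeled vertices have EPPA number at most $2^{\delta n}$.
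\end{Cor}

For instance, there are at least $2^{\lfloor n^2/4\rfloor}$ bipartite graphs on $n$ labeled vertices.
Thus almost all bipartite graphs have exponential EPPA numbers, and the same is true in any class of graphs containing them.

For the upper bound, we use the well-known embedding of a graph into a symplectic graph (see \cite{GR}), together with Witt's extension theorem.

\begin{Prop}\label{prop:witt}
If the adjacency matrix of a graph $\Gamma$ of order $n$ has nullity $\nu$ over $\mathbb F_2$, then $\eppa(\Gamma)<2^{n+\nu}$.
\end{Prop}

\begin{proof}
The adjacency matrix defines an alternating bilinear form on the $\mathbb F_2$-space with basis $X$, the vertex set of $\Gamma$, and the radical of this form has dimension $\nu$.
By adjoining $\nu$ vectors dual to a basis of the radical, we embed this space into a non-degenerate symplectic space $V$ of dimension $n+\nu$.
Let $\Delta$ be the graph on the non-zero vectors of $V$ in which two vectors are adjacent if they are not orthogonal.
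Then $\Delta$ induces $\Gamma$ on $X$.
Since $X$ is linearly independent, each partial automorphism of $\Gamma$ extends to an isometry between two subspaces of $V$.
By Witt's theorem \cite[Chapter 7]{Tay}, it extends further to an isometry of $V$, which is an automorphism of $\Delta$.
\end{proof}

We have now everything needed for the main result.

\begin{Thm}[EPPA numbers of random graphs]\label{thm:random}
There is an absolute constant $c>0$ such that the following hold:
\begin{enumerate}
\item\label{ran:i} for every $p=p(n)$ with $0<p\le1/2$, asymptotically almost surely
\[
\eppa(\RG(n,p))>2^{cnp};
\]
\item\label{ran:ii} the expected value of $\eppa(\RG(n,1/2))$ is less than $3\cdot2^n$.
\end{enumerate}
Moreover, for every fixed $0<p<1$, asymptotically almost surely $\eppa(\RG(n,p))=2^{\Theta(n)}$.
\end{Thm}

\begin{proof}
Choose $0<c\le1/2$ so small that $20c\,(1+\log(K/2c))\le1/16$.
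If $cnp<\log n$, then the inequality in (\ref{ran:i}) holds for every graph of order $n$, so assume that $cnp\ge\log n$.
Since $1/p\ge2$, we have $K/(2cp)\le(1/p)^{1+\log(K/2c)}$.
By (\ref{eq:delta}) with $\delta=cp$, the number of graphs with EPPA number at most $2^{cnp}$ is at most
\[
\left(\frac K{2cp}\right)^{20cpn^2}\le p^{-pn^2/16}.
\]
A given graph with at least $pn^2/4$ edges occurs as $\RG(n,p)$ with probability at most $p^{pn^2/4}$.
By Chebyshev's inequality, the probability that $\RG(n,p)$ has fewer than $pn^2/4$ edges is $O(1/pn^2)$.
Hence the probability that $\eppa(\RG(n,p))\le2^{cnp}$ is at most $O(1/pn^2)+p^{3pn^2/16}$, which tends to $0$.

For (\ref{ran:ii}), let $M$ be the adjacency matrix of $\RG(n,1/2)$ over $\mathbb F_2$, and let $\nu$ be its nullity.
Then $M$ is a uniformly random alternating matrix, and this distribution is invariant under the changes of basis $M\mapsto B^{\top}MB$.
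So, for any non-zero vector $z$, the probability that $Mz=0$ equals the probability that the first column of $M$ is zero, which is $2^{1-n}$.
The expected size $2^\nu$ of the kernel of $M$ is therefore $1+(2^n-1)2^{1-n}<3$, and (\ref{ran:ii}) follows from Proposition \ref{prop:witt}.

The last assertion follows from (\ref{ran:i}), applied to the complement if $p>1/2$, and from the bound $\eppa(\Gamma)\le n2^{n-1}$ of \cite{EHKN}.
\end{proof}

\begin{Rem}
If $np\ge\log n$, then the maximum degree $d$ of $\RG(n,p)$ is asymptotically almost surely $O(np)$, and (\ref{eq:HL}) gives $\eppa(\RG(n,p))\le(en)^d=2^{O(np\log n)}$.
Throughout this range, the exponent in Theorem \ref{thm:random}(\ref{ran:i}) is thus correct up to a factor of order $\log n$.
\end{Rem}

\section{When is the witness of Herwig and Lascar a smallest one?}\label{sec:exact}

If a graph has an independent set of size greater than $10\ell$, then the first case of Theorem \ref{thm:structure} cannot occur, and no counting is needed.
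For triangle-free graphs of fixed maximum degree $d$, it is shown in \cite{BCHK} that the EPPA number is of order $n^d$.
We determine it exactly for the large connected ones.

\begin{Thm}[EPPA numbers of triangle-free graphs of bounded degree]\label{thm:exact}
For every $d\ge2$, there is an integer $n_0$ such that every connected triangle-free graph $\Gamma$ with $n\ge n_0$ vertices, $q$ edges and maximum degree $d$ satisfies
\[
\eppa(\Gamma)=\binom{dn-q}d.
\]
\end{Thm}

\begin{proof}
By (\ref{eq:HL}), only the lower bound has to be proved.
Throughout, $n$ is large in terms of $d$.
Put $N=\eppa(\Gamma)\le(dn)^d$ and $\ell=\lceil\log N\rceil=O(\log n)$.
The graph $\Gamma=(X,E)$ is non-degenerate, since a connected degenerate graph on $n\ge2$ vertices has a vertex of degree at least $n/2$.
It has an independent set $Y$ with $|Y|\ge n/(d+1)>10\ell$, and $Y$ is symmetric for the monoid induced by any host.
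Thus case (\ref{str:ii}) of Theorem \ref{thm:structure} holds, with $m\ge n/(d+1)$.
Condition (a) gives $(m/\ell)^s\le(dn)^d$, and therefore $s\le d$.

By (b), the number $|T_x\cap T_y|$ takes a single value $\lambda$ on the non-edges $\{x,y\}$, and a single value $\mu$ on the edges.
By Lemma \ref{lem:sunflower}(\ref{sun:i}), the family $(T_y)_{y\in Y}$ is a sunflower, and its kernel $Q$ has size $\lambda$.
Every vertex forms a non-edge with at least $|Y|-d-1>s$ members of $Y$, so every $T_x$ contains $Q$ by Lemma \ref{lem:sunflower}(\ref{sun:ii}).
Hence $T_x\cap T_y=Q$ for every non-edge, and $\mu>\lambda$ by (c).

Let $x$ be a vertex of degree $d$.
Its neighbors $y$ are pairwise non-adjacent, so the sets $(T_x\cap T_y)\setminus Q$ are pairwise disjoint.
It follows that
\[
d\ge s\ge\lambda+d(\mu-\lambda),
\]
which forces $s=d$, $\lambda=0$ and $\mu=1$.
Thus the sets of the two ends of an edge $f$ share exactly one point $a_f$.
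Since $\Gamma$ has no triangles, no point of $D$ lies in three of the sets.
Consequently, their union has exactly $dn-q$ points.

We claim that $r=1$.
Give an edge $f$ the color $i$ if $a_f\in D_i$.
By (a), all $r$ colors occur at a vertex of degree $d$, and in particular $r\le d$.
As $\Gamma$ is connected, some color, say $1$, is used on at least $(n-1)/d$ edges.
Call two edges \emph{distant} if their ends are four distinct vertices which span no further edge.
Every edge is distant from all but at most $2d^2$ edges.

If $r\ge2$, we can therefore choose an edge $f_0$ of color $2$, an edge $f_1$ of color $1$ distant from $f_0$, and an edge $f_2$ of color $1$ distant from $f_1$.
There is a partial automorphism which fixes the ends of $f_1$ and maps $f_2$ onto $f_0$.
An element of $W(m,r)$ inducing it fixes $a_{f_1}$, and so it maps $D_1$ onto itself.
But it also maps $a_{f_2}\in D_1$ to $a_{f_0}\in D_2$, a contradiction.

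Hence $r=1$ and $m\ge dn-q$, and (a) yields $N\ge\binom md\ge\binom{dn-q}d$.
\end{proof}

Taking $d=2$ and $q=n$, we obtain the solution of Problem \ref{probl:cycles}.

\begin{Cor}
We have $\eppa(C_n)=\binom n2$ for all sufficiently large $n$.
\end{Cor}

Some restriction on $n$ is necessary here.
As noted in \cite{BCHK}, the cycle $C_6$ is an induced subgraph of the line graph of $K_{3,3}$, which is a witness for itself and has $9$ vertices rather than $15$.

We end with two questions left open by Theorem \ref{thm:random}.
The constant $c$ given by our proof is small, while we know of no construction that does substantially better than Proposition \ref{prop:witt} for a typical graph.

\begin{Probl}
Is it true that $\eppa(\Gamma)=2^{(1+o(1))n}$ for almost all graphs $\Gamma$ of order $n$?
\end{Probl}

Furthermore, the counting argument does not point to any particular graph.

\begin{Probl}
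Find explicit graphs of order $n$ whose cliques and independent sets have $o(n)$ vertices, and whose EPPA numbers are exponential in $n$.
Do the Paley graphs have exponential EPPA numbers?
\end{Probl}

\end{document}
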